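# Rigidity of complete isomorphisms and the exact scope of Arias's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arias proved that the free group factors are completely isomorphic to one another, and likewise the reduced C\*-algebras of free groups. We determine all von Neumann algebras that are weak\*-continuously completely isomorphic to a free group factor: they are those that both contain one and embed in one. The main tool turns a normal completely bounded surjection, of any norm, into a \*-homomorphism in the opposite direction. We also prove a converse to the C\*-algebraic part of Arias's theorem, extend the von Neumann algebraic part to all groups with a co-amenable non-abelian free subgroup, and show that Connes embeddability is invariant under complete isomorphism.

## 1. Introduction

We abbreviate "completely bounded" to "cb". For operator spaces, $X\simeq Y$ means that $X$ and $Y$ are completely isomorphic, and $X\prec Y$ means that $\mathrm{id}_X$ factors through $Y$ by cb maps. For von Neumann algebras, $M\hookrightarrow N$ means that there is an injective normal \*-homomorphism, not necessarily unital. A *tracial* algebra is a von Neumann algebra with a faithful normal tracial state $\tau$. Throughout, $2\le n\le\infty$.

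### Known results

Arias [Ar] proved that $L(F_n)\simeq L(F_\infty)$ and $C^*_r(F_n)\simeq C^*_r(F_\infty)$. Haagerup, Rosenthal and Sukochev [HRS, §7] proved the corresponding statement for preduals.

In October 2026, OpenAI announced that the $L(F_n)$ are in fact \*-isomorphic. Shlyakhtenko [Sh1] gives a self-contained proof, and he had earlier shown that surface groups have free group factors [Sh2]. What remains of Arias's problem is therefore to decide which *other* algebras lie in these complete isomorphism classes.

The Banach space structure sees very little: $L(F_n)$ is isomorphic to $B(\ell_2)$ as a Banach space [Pi2]. Complete isomorphisms preserve injectivity, by work of Christensen–Sinclair, Pisier and Haagerup [CS2, Pi1, Pi2]. Preduals detect finiteness [HRS], and they distinguish many hyperfinite factors [HM]. As far as I know, \*-homomorphisms between general II$_1$ factors have been recovered from operator space data only for complete isometries [JRS] or distortion close to 1 [RR].

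### New results

**Theorem A.** For a von Neumann algebra $M$, the following are equivalent.

1. There is a weak\*-continuous complete isomorphism $M\to L(F_n)$; that is, $M_*\simeq L(F_n)_*$.
2. There are normal cb surjections $L(F_n)\to M$ and $M\to L(F_n)$.
3. $M\hookrightarrow L(F_n)$ and $L(F_n)\hookrightarrow M$.

In particular, if a discrete group $\Gamma$ contains $F_2$, then its Fourier algebra is completely isomorphic to that of $F_2$ if and only if $L(\Gamma)\hookrightarrow L(F_2)$.

Theorem A rests on the following general result.

**Theorem B.** Let $M$ be a tracial algebra with separable predual, and let $N$ have a faithful normal semifinite trace. If there is a normal cb surjection $N\to M$, then there is a nonzero normal \*-homomorphism $\theta:M\to N\bar\otimes B(\ell_2)$ such that $\theta(1)$ has finite trace.

Consequently, for II$_1$ factors $M,N$ with separable preduals,
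$$(M\bar\otimes B(\ell_2))_*\simeq(N\bar\otimes B(\ell_2))_*$$
if and only if each of $M,N$ embeds in a matrix algebra over the other.

For reduced C\*-algebras, no continuity hypothesis is needed.

**Theorem C.** Let $\Gamma$ be a countable non-amenable group.

1. If $C_r^*(\Gamma)\simeq C_r^*(F_n)$, or merely $C_r^*(\Gamma)\prec C_r^*(F_n)$, then $L(\Gamma)\hookrightarrow L(F_n)$.
2. If $\Gamma$ is ICC, $\Lambda$ is an ICC hyperbolic group and $C_r^*(\Gamma)\prec C_r^*(\Lambda)$, then $L(\Gamma)\hookrightarrow M_k(L(\Lambda))$ for some $k$.

The last two results concern complete isomorphisms that need not be normal.

**Theorem D.** Let $H$ be a co-amenable subgroup of a countable group $\Gamma$, meaning that $\Gamma/H$ has a $\Gamma$-invariant mean. If $L(H)\simeq L(F_2)$, then $L(\Gamma)\simeq L(F_2)$. In particular, $L(\Gamma)\simeq L(F_2)$ whenever $\Gamma$ has a non-abelian free normal subgroup with amenable quotient, or is the fundamental group of a finite-volume hyperbolic 3-manifold.

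**Theorem E.** A II$_1$ factor with separable predual that is the image of a QWEP C\*-algebra under a cb map is QWEP. Hence Connes embeddability of such factors is invariant under complete isomorphism.

**Examples.** Let $\Gamma=F_2\times K$ with $K$ countably infinite and amenable. Then $L(\Gamma)\not\hookrightarrow L(F_2)$ by Ozawa's solidity theorem [Oz1], so Theorem D reaches algebras that no \*-isomorphism theorem can. Theorems D, A and C give
$$L(\Gamma)\simeq L(F_2),\qquad L(\Gamma)_*\not\simeq L(F_2)_*,\qquad C^*_r(\Gamma)\not\simeq C_r^*(F_2).$$
Thus weak\*-continuity cannot be dropped from Theorem A. The two non-isomorphisms also hold for every ICC property (T) group, including the hyperbolic ones, since its factor does not embed in a free group factor [CJ].

I do not classify the algebras that are completely isomorphic to $L(F_2)$ by non-normal maps, and I do not know whether the implication in Theorem C(1) can be reversed. The 2026 isomorphism theorems are not used below.

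**Sources of ideas.** The new ingredient is Lemma 5. It was suggested by the fact that Herz–Schur multipliers are weakly almost periodic [Xu], and so have an invariant mean even on non-amenable groups. Its proof uses the classical martingale argument for bounded harmonic functions. The last step of Proposition 6 is Popa's convexity argument [Po]. The use of the Akemann–Ostrand property in §6 is inspired by [Oz1]. The positive results use Pełczyński's method, as in [CS1, Ar].

## 2. Preliminaries

Put $L=L(F_\infty)$. Inner products are linear in the first variable. We use three standard facts.

**(F1)** A normal cb map $V:P\to B(H)$ has the form $V(y)=A^*\sigma(y)B$, where $\sigma$ is a normal representation and $A,B$ are bounded. To see this, take the usual factorization [Pa, Ch. 8] and keep the normal part of the representation.

**(F2)** Let $N$ be tracial. Every countably generated normal Hilbert $N$-module embeds in $L_2(N)\otimes\ell_2$. The commutant of $N$ on any normal module has a canonical faithful normal semifinite trace $\mathrm{Tr}$. It satisfies $\mathrm{Tr}(X^*X)=\mathrm{Tr}(XX^*)$ for bounded module maps $X$ between two modules. For the right module $L_2(N)\otimes\ell_2$, the commutant is $N\bar\otimes B(\ell_2)$ with its usual trace. See [AP, Ch. 8].

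**(F3)** Every nonzero finite-trace corner of $L\bar\otimes B(\ell_2)$ is isomorphic to $L$ [Ra]. In particular, $M_k(L)\cong L$ and $\ell_\infty(L)\hookrightarrow L$.

**Lemma 1.** Let $P$ be a von Neumann algebra, $M$ a tracial algebra, and $V:P\to M$ a normal cb map. There is $\varphi\in P_*^+$ such that
$$\|V(y)\|_2^2\le\min\{\varphi(y^*y),\varphi(yy^*)\}\qquad(y\in P).$$
Hence $\|V(y-eye)\|_2\le2\|y\|\varphi(1-e)^{1/2}$ for every projection $e\in P$.

*Proof.* Apply (F1) with $H=L_2(M)$. Then
$$\|V(y)\|_2\le\|A\|\,\|\sigma(y)B1\|,\qquad \|V(y)\|_2=\|V(y)^*\|_2\le\|B\|\,\|\sigma(y^*)A1\|.$$
Take for $\varphi$ a large multiple of the sum of the vector functionals at $B1$ and $A1$. For the last claim, write $y-eye=y(1-e)+(1-e)ye$. ∎

**Lemma 2 (Pełczyński).** Let $p\in\{1,\infty\}$ and $Z\simeq\ell_p(Z)$. If $X\prec Z\prec X$, then $X\simeq Z$.

*Proof.* Write $Z\simeq X\oplus Y$ and $X\simeq Z\oplus W$. Then $Z\simeq\ell_p(X)\oplus\ell_p(Y)\simeq X\oplus Z$. Also $X\simeq Z\oplus Z\oplus W\simeq Z\oplus X$. ∎

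**Lemma 3.** Let $M$ be tracial. If every nonzero central summand of $M$ has a nonzero normal \*-homomorphism into $L$, then $M\hookrightarrow L$.

*Proof.* A nonzero normal \*-homomorphism is injective on some nonzero central summand. So a maximal orthogonal family of nonzero central projections $z_i$ with $Mz_i\hookrightarrow L$ has sum 1. The family is countable, hence $M\hookrightarrow\ell_\infty(L)\hookrightarrow L$. ∎

## 3. Stationary means

Let $G$ be a countable group and $\mu$ a probability measure on $G$ with full support. For a mean $m$ on $\ell_\infty(G)$, write $m_gF(g)=m(F)$. Call $m$ *stationary* if
$$m_gF(g)=\sum_s\mu(s)\,m_gF(gs)\qquad(F\in\ell_\infty(G)).\tag{1}$$
Then (1) also holds for every convolution power $\mu^{*j}$. Any weak\* cluster point of the averages $\frac1l\sum_{j=1}^l\mu^{*j}$ is stationary.

In this section we fix a stationary mean $m$ and a tracial algebra $N$.

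### A Hilbert module

Let $\mathcal H$ be the Hilbert space obtained from $\ell_\infty(G,N)$ by separation and completion for the form
$$\langle c,c'\rangle=m_g\,\tau(c'(g)^*c(g)).$$
The algebra $N$ acts on $\mathcal H$ by right multiplication. The action is normal, because $|\langle cy,c\rangle|\le\|c\|_\infty^2\|y\|_1$. So for fixed $\xi\in\mathcal H$ and projections $p\in N$,
$$\|\xi(1-p)\|\to0\quad\text{as }\tau(1-p)\to0.\tag{2}$$

For $f\in\ell_\infty(G,L_2(N))$, the Riesz theorem defines a vector $[f]\in\mathcal H$ by
$$\langle[f],c\rangle=m_g\,\tau(c(g)^*f(g))\qquad(c\in\ell_\infty(G,N)).$$
The map $f\mapsto[f]$ is linear, satisfies $[fy]=[f]y$ for $y\in N$, and
$$\|[f]\|^2\le m_g\|f(g)\|_2^2.$$
Equality holds when $f$ is bounded in operator norm, since $[f]$ is then the class of $f$. In general the inequality may be strict. We write $f_s(g)=f(gs)$.

### Factorizable functions

Let $\mathcal N=N\bar\otimes B(\ell_2)$, with trace $\mathrm{Tr}$, and identify $N$ with $e_{11}\mathcal Ne_{11}$. Put
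$$\mathrm{Row}=e_{11}L_2(\mathcal N),\qquad \mathrm{Col}=L_2(\mathcal N)e_{11}.$$
Call $f\in\ell_\infty(G,L_2(N))$ *factorizable* if there are $\|\cdot\|_2$-bounded functions $\alpha:G\to\mathrm{Row}$ and $\beta:G\to\mathrm{Col}$ such that
$$f(gh)=\alpha(g)\beta(h)\quad\text{in }L_1(N)\qquad(g,h\in G).$$

Fix such an $f$, scaled so that $\|\alpha(g)\|_2\le 1$ and $\|\beta(h)\|_2\le1$. For positive integers $R,S$, define projections in $N$ by
$$e_g^R=1_{[0,R]}(\alpha(g)\alpha(g)^*),\qquad p_h=1_{[0,S]}(\beta(h)^*\beta(h)),$$
and put
$$a_R(g)=e_g^R\alpha(g),\qquad b(h)=\beta(h)p_h.$$
The dependence on $S$ is suppressed. We have
$$\|a_R(g)\|^2\le R,\quad\|b(h)\|^2\le S,\quad\tau(1-e_g^R)\le1/R,\quad\tau(1-p_h)\le1/S.$$
For $k\in G$, define a bounded right module map $X_{R,k}:\mathrm{Col}\to\mathcal H$ and a number $\delta_R(k)$ by
$$X_{R,k}\,b=[g\mapsto a_R(gk)b],\qquad \delta_R(k)=\sup_{R'\ge R}m_g\|a_{R'}(gk)-a_R(gk)\|_2^2.$$

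**Lemma 4.**

(a) $\delta_R(1)\to0$ as $R\to\infty$, and $\sum_k\mu^{*j}(k)\delta_R(k)=\delta_R(1)$ for all $j$.

(b) $\|[f_{kh}]p_h-X_{R,k}\,b(h)\|^2\le S\,\delta_R(k)$ for all $k,h\in G$.

*Proof.* (a) For $R'\ge R$,
$$\|a_{R'}(g)-a_R(g)\|_2^2=\|a_{R'}(g)\|_2^2-\|a_R(g)\|_2^2,$$
and this increases with $R'$. The sequence $m_g\|a_R(g)\|_2^2$ is increasing and bounded by 1, which gives the first claim. The second follows from (1) and monotone convergence in the sum over $k$.

(b) We have $a_{R'}(gk)b(h)=e^{R'}_{gk}f(gkh)p_h$. These elements are bounded in $L_2(N)$, uniformly in $g$ and $R'$. By Cauchy–Schwarz,
$$\|(1-e^{R'}_{gk})f(gkh)p_h\|_1\le R'^{-1/2}\sup_x\|f(x)\|_2.$$
Testing against $\ell_\infty(G,N)$ shows that $X_{R',k}b(h)\to[f_{kh}]p_h$ weakly in $\mathcal H$ as $R'\to\infty$. Moreover,
$$\|X_{R',k}b(h)-X_{R,k}b(h)\|^2\le S\,\delta_R(k)\qquad(R'\ge R).$$
The claim follows from weak lower semicontinuity of the norm. ∎

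The next lemma shows that the stationary mean behaves like an invariant mean on factorizable functions.

**Lemma 5.** If $f$ is factorizable, then $\|[f_s]\|=\|[f]\|$ for every $s\in G$.

*Proof.* Keep the notation above. The elements $a_R(g)^*a_R(g)$ have norm at most $\sqrt R$ in the Hilbert space $L_2(\mathcal N)$. So we can form the weak mean
$$T_R(k)=m_g\big(a_R(gk)^*a_R(gk)\big)\in L_2(\mathcal N),\qquad\|T_R(k)\|_2^2\le R.$$
If $b\in\mathrm{Col}$ is a bounded operator, then
$$\|X_{R,k}b\|^2=m_g\|a_R(gk)b\|_2^2=\mathrm{Tr}(T_R(k)\,bb^*).\tag{3}$$

By (1), $T_R(k)=\sum_t\mu(t)T_R(tk)$. Therefore
$$\sum_t\mu(t)\|T_R(tk)-T_R(k)\|_2^2=\sum_t\mu(t)\|T_R(tk)\|_2^2-\|T_R(k)\|_2^2.$$
Average this over $k$ with respect to $\mu^{*j}$ and sum over $j$. The right side telescopes, so
$$\sum_{j\ge0}\sum_{k,t}\mu^{*j}(k)\mu(t)\,\|T_R(tk)-T_R(k)\|_2^2\le R.\tag{4}$$

Fix $s\in G$ and $\varepsilon>0$. By (2), choose $S$ so that
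$$\|[f](1-p)\|\le\varepsilon\quad\text{and}\quad\|[f_s](1-p)\|\le\varepsilon$$
for all projections $p$ with $\tau(1-p)\le1/S$.

By Lemma 4(a), for every $j$ the $\mu^{*j}$-average of $k\mapsto\delta_R(k)+\delta_R(sk)$ is at most $(1+\mu(s)^{-1})\delta_R(1)$. Choose $R$ so that this is less than $\varepsilon^2/(2S)$.

By (4), choose $j$ so that the $\mu^{*j}$-average of $\|T_R(sk)-T_R(k)\|_2$ is also less than $\varepsilon^2/(2S)$. Then some $k\in G$ satisfies
$$\delta_R(k)+\delta_R(sk)+\|T_R(sk)-T_R(k)\|_2<\varepsilon^2/S.$$

Put $h=k^{-1}$ and $b=b(h)$. Apply Lemma 4(b) to the pairs $(k,h)$ and $(sk,h)$. With the choice of $S$, this gives
$$\|[f]-X_{R,k}b\|\le2\varepsilon,\qquad\|[f_s]-X_{R,sk}b\|\le2\varepsilon.$$
Since $\|bb^*\|_2\le\sqrt S$, (3) gives
$$\big|\,\|X_{R,sk}b\|^2-\|X_{R,k}b\|^2\big|\le\varepsilon^2.$$
Hence $\big|\,\|[f_s]\|-\|[f]\|\,\big|\le5\varepsilon$, and $\varepsilon$ was arbitrary. ∎

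## 4. From cb maps to homomorphisms

**Proposition 6.** Let $M$ be tracial. Let $g\mapsto u_g$ be a homomorphism from a countable group $G$ to the unitary group of $M$, whose image generates $M$. Let $m$ be a stationary mean on $G$.

Let $N$ have a faithful normal semifinite trace, and let $V:N\to M$ be normal and cb. Suppose that some bounded family $(y_g)$ in $N$ satisfies
$$m_g\,\tau(V(y_g)u_g)\ne0.\tag{5}$$
Then there is a nonzero normal \*-homomorphism $\theta:M\to N\bar\otimes B(\ell_2)$ such that $\theta(1)$ has finite trace.

*Proof.* **Step 1: reduction to a tracial algebra.** Let $d\in L_1(N)_+$ be the density of the functional $\varphi$ from Lemma 1, and put $e=1_{[1/l,l]}(d)$. This projection has finite trace, and $\varphi(1-e)\to0$ as $l\to\infty$. By Lemma 1, for large $l$, (5) still holds with $ey_ge$ in place of $y_g$.

On $eNe$, the functional $\varphi$ is dominated by $l$ times the trace. Replacing $N$ by $eNe$, we may therefore assume that $N$ is tracial and
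$$\|V(y)\|_2\le C\|y\|_2\qquad(y\in N).$$
There is then a bounded linear map $v:L_2(M)\to L_2(N)$ with
$$\tau(y\,v(x))=\tau(V(y)x).$$

**Step 2: factorization.** The space $L_2(M)$ is separable. So (F1) and (F2) give
$$V(y)=A^*(y\otimes1)B,\qquad A,B:L_2(M)\to L_2(N)\otimes\ell_2.$$
After scaling $V$, we may assume $\|A\|,\|B\|\le1$.

Let $\alpha(g)$ be the row with entries $(Bu_g)_i$, and let $\beta(h)$ be the column with entries $((Au_h^*)_i)^*$. Both have $L_2$-norm at most 1. For $y\in N$,
$$\tau(y\,v(u_{gh}))=\langle V(y)u_g,u_h^*\rangle=\langle(y\otimes1)Bu_g,Au_h^*\rangle=\tau(y\,\alpha(g)\beta(h)).$$
Thus
$$v(u_{gh})=\alpha(g)\beta(h).\tag{6}$$

**Step 3: a normal representation of $M$.** Let $\mathcal F$ be the space of finite sums
$$f(g)=\sum_iv(u_{gh_i})w_i\qquad(h_i\in G,\ w_i\in N).$$
It is invariant under $f\mapsto f_s$ and under right multiplication by $N$. Each $f\in\mathcal F$ is factorizable, because (6) gives $f(gh)=\alpha(g)\sum_i\beta(hh_i)w_i$.

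Let $\mathcal K\subset\mathcal H$ be the closure of $\{[f]:f\in\mathcal F\}$. By Lemma 5, the formula
$$\pi(s)[f]=[f_s]$$
is well defined and isometric. Since $(f_t)_s=f_{st}$, it gives a unitary representation of $G$ on $\mathcal K$. This representation commutes with $N$.

The vector $\zeta=[g\mapsto v(u_g)]$ is nonzero, since its inner product with $(y_g^*)_g$ is the number in (5).

For $w\in N$, the map
$$x\mapsto[g\mapsto v(u_gx)w]$$
is bounded from $L_2(M)$ to $\mathcal K$, and it intertwines left multiplication by $u_s$ with $\pi(s)$. Here we use that the $u_h$ span a dense subspace of $L_2(M)$. The ranges of these maps span a dense subspace of $\mathcal K$.

By polar decomposition, every nonzero subrepresentation of $\pi$ therefore contains a copy of a nonzero subrepresentation of $L_2(M)$. By maximality, $\pi$ is a direct sum of such copies. Hence $\pi$ extends to a normal representation of $M$, which commutes with $N$.

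**Step 4: an invariant submodule of finite dimension.** Use the notation of §3 for $f(g)=v(u_g)$ and the factorization (6). Put $\varepsilon=\|\zeta\|/4$.

By (2), choose $S$ so that $\|\zeta(1-p_h)\|\le\varepsilon$ for all $h$. Since $\pi$ commutes with $N$, we also have $\|(\pi(h)\zeta)(1-p_h)\|\le\varepsilon$. Next choose $R$ with $S\delta_R(1)\le\varepsilon^2$.

Let $X=P_{\mathcal K}X_{R,1}:\mathrm{Col}\to\mathcal K$, where $P_{\mathcal K}$ is the orthogonal projection. By Lemma 4(b),
$$\|\pi(h)\zeta-Xb(h)\|\le2\varepsilon\qquad(h\in G).$$
Since $\|b(h)\|_2\le1$, it follows that
$$\|X^*\pi(h)\zeta\|\ge|\langle\pi(h)\zeta,Xb(h)\rangle|\ge\|\zeta\|^2/2\qquad(h\in G).\tag{7}$$

Let $\mathcal P$ be the commutant of $N$ on $\mathcal K$. Then $XX^*\in\mathcal P$, and by (F2),
$$\mathrm{Tr}(XX^*)=\sum_i\|Xe_{i1}\|^2\le\sum_im_g\|a_R(g)e_{i1}\|_2^2\le1.$$
The last inequality holds because it holds for every finite partial sum.

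Let $\mathcal C\subset\mathcal P$ be the weak\*-closed convex hull of the operators $\pi(h)^*XX^*\pi(h)$, $h\in G$. It is weak\*-compact. Every $z\in\mathcal C$ is positive and has $\mathrm{Tr}(z)\le1$. By (7), it also satisfies $\langle z\zeta,\zeta\rangle\ge\|\zeta\|^4/4$.

The function $z\mapsto\mathrm{Tr}(z^2)$ is finite, weak\* lower semicontinuous and strictly convex on $\mathcal C$. Its unique minimizer $z$ is nonzero. By uniqueness, it commutes with $\pi(G)$, and hence with $\pi(M)$.

For small $c>0$, the projection $r=1_{[c,\infty)}(z)$ is nonzero, has finite trace and commutes with $\pi(M)$. The module $r\mathcal K$ is countably generated, because $r\mathcal Pr$ has a faithful finite trace. By (F2), $r\mathcal Pr$ is isomorphic to a finite-trace corner of $N\bar\otimes B(\ell_2)$. Take $\theta(x)=\pi(x)r$. ∎

## 5. Proofs of Theorems B and A

An embedding $M\hookrightarrow N$ of tracial algebras has a normal completely positive left inverse: compress to the corner and apply the trace-preserving conditional expectation. So it gives both $M\prec N$ and $M_*\prec N_*$.

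**Proof of Theorem B.** Let $V:N\to M$ be a normal cb surjection. Choose a countable group $G$ of unitaries generating $M$, and a stationary mean on $G$. By the open mapping theorem, there is a bounded family $(y_g)$ with $V(y_g)=g^*$. The number in (5) then equals 1, and Proposition 6 gives $\theta$.

For the second assertion, put $X=(M\bar\otimes B(\ell_2))_*$ and $Y=(N\bar\otimes B(\ell_2))_*$.

If $X\simeq Y$, there is a normal cb surjection $N\bar\otimes B(\ell_2)\to M$. Since $M$ and $N$ are factors, the first assertion gives $M\hookrightarrow M_k(N)$ for some $k$. The other embedding follows by symmetry.

Conversely, suppose both embeddings exist. Tensoring them and their left inverses with $B(\ell_2)$ gives $X\prec Y\prec X$. The normal expectation of $B(\ell_2)$ onto its diagonal gives $\ell_1(X)\prec X$. By Lemma 2, $X\simeq\ell_1(X)\simeq Y$. ∎

**Proof of Theorem A.** First let $n=\infty$. The implication (1)⇒(2) is clear.

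(3)⇒(1). The algebra $M$ is tracial, and by (F3),
$$M\hookrightarrow\ell_\infty(L)\hookrightarrow L\hookrightarrow M.$$
So $M_*\prec\ell_1(L_*)\prec M_*$, and Lemma 2 gives $M_*\simeq\ell_1(L_*)$. The same applies to $L$ itself, so $M_*\simeq L_*$.

(2)⇒(3). The preadjoint of the surjection $L\to M$ embeds $M_*$ isomorphically in $L_*$. In particular, $M_*$ is separable.

The trace class does not embed as a Banach space in the predual of a finite von Neumann algebra [HRS, Cor. 1.2]. It does embed in the predual of every non-finite one, since such an algebra has a summand of the form $Q\bar\otimes B(\ell_2)$. So $M$ is finite, and hence tracial.

Theorem B applies to each nonzero central summand of $M$. With (F3) and Lemma 3, it gives $M\hookrightarrow L$.

Applied to the surjection $M\to L$, Theorem B gives a nonzero normal $\theta:L\to M\bar\otimes B(\ell_2)$ such that $q=\theta(1)$ has finite trace. Let $\mathrm{ctr}$ be the extended centre-valued trace of $M\bar\otimes B(\ell_2)$, normalized by $\mathrm{ctr}(1\otimes e_{11})=1$. Since $\mathrm{ctr}(q)$ is integrable, there are a central projection $z$ and an integer $k$ with $zq\ne0$ and $\mathrm{ctr}(zq)\le k$.

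Take a projection $p\in L$ of trace $1/k$. Then $\mathrm{ctr}(z\theta(p))\le1$, so $z\theta(p)$ is subequivalent to $1\otimes e_{11}$. The map $z\theta(\cdot)$ is injective because $L$ is a factor. Hence $L\cong pLp\hookrightarrow M$.

Finally, $F_n$ and $F_\infty$ contain copies of each other. So condition (3) does not depend on $n$, and (3)⇒(1) gives $L(F_n)_*\simeq L_*$. Hence (1) and (2) do not depend on $n$ either. ∎

## 6. Reduced C\*-algebras: proof of Theorem C

Let $\Lambda$ be a hyperbolic group. Put $D=C_r^*(\Lambda)$ and $N=L(\Lambda)$, and let $J$ be the canonical conjugation on $L_2(N)$. We use three known results.

- **Weak amenability** [Oz3]. There are finitely supported Fourier multipliers $\Phi_i:N\to D$ with $\sup_i\|\Phi_i\|_{cb}<\infty$ and $\Phi_i(y)\to y$ in norm for all $y\in D$.
- **The Akemann–Ostrand property** ([AO] for free groups, [HG] in general; see also [Oz1]). For $y_1,\dots,y_k\in D$, the essential norm of $\sum y_iJy_iJ$ is at most $\|\sum y_i\otimes\bar y_i\|_{D\otimes_{\min}\bar D}$.
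- **Pisier's interpolation formula** [Pi1]. On $N^k$, the complex interpolation norm with parameter $1/2$ between $\|\sum y_i^*y_i\|^{1/2}$ and $\|\sum y_iy_i^*\|^{1/2}$ equals $\|\sum y_iJy_iJ\|_{B(L_2(N))}^{1/2}$.

Let $U:C_r^*(\Gamma)\to D$ and $W:D\to C_r^*(\Gamma)$ be cb maps with $WU=\mathrm{id}$. Fix a nonzero central projection $z\in L(\Gamma)$. Put $M=zL(\Gamma)$, with its normalized trace, and set
$$u_g=z\lambda(g),\qquad y_g=U(\lambda(g)^*).$$
We shall verify the hypothesis of Proposition 6.

**Extension.** Let $V:N\to M$ be a point-weak\* cluster point of the maps $y\mapsto zW(\Phi_i(y))$. It is cb, and $V(y_g)=u_g^*$.

Let $\tilde V:N^{**}\to M$ be its normal extension. Let $c\in N^{**}$ be the central projection that supports exactly the normal functionals on $N$. Write $V=V_0+V_1$, where
$$V_0(y)=\tilde V(cy),\qquad V_1(y)=\tilde V((1-c)y).$$
Both maps are cb, and $V_0$ is normal.

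**The singular part.** Apply Lemma 1 to $\tilde V$ on $(1-c)N^{**}$. This gives a singular positive functional $\psi$ on $N$ such that
$$\|V_1(y-pyp)\|_2\le2\|y\|\psi(1-p)^{1/2}$$
for all projections $p\in N$.

Every nonzero projection of $N$ dominates a nonzero $\psi$-null projection [Ta, Thm. III.3.8]. So 1 is a countable orthogonal sum of $\psi$-null projections. Hence there are projections $p_j\downarrow0$ with
$$V_1(y)=V_1(p_jyp_j)\qquad(y\in N).$$

The map $(x_i)\mapsto(V_1(x_i))$ from $N^k$ to $\ell_2^k(L_2(M))$ has norm at most $\|V_1\|_{cb}$ for both the row norm and the column norm. By interpolation,
$$\sum_i\|V_1(x_i)\|_2^2\le\|V_1\|_{cb}^2\,\Big\|\sum_ix_iJx_iJ\Big\|.$$
Replace $x_i$ by $p_jx_ip_j$. The left side does not change. The operator on the right is compressed by the projections $p_jJp_jJ$, which tend strongly to 0. So the inequality also holds with the essential norm on the right.

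For $x_i\in D$, the Akemann–Ostrand property now gives
$$\sum_i\|V_1(x_i)\|_2^2\le\|V_1\|_{cb}^2\,\Big\|\sum_ix_i\otimes\bar x_i\Big\|_{\min}.$$
Take $x_g=\nu(g)^{1/2}y_g$, where $\nu\ge0$ is finitely supported on $\Gamma$. We have $\|U\otimes\bar U\|\le\|U\|_{cb}^2$, and $\lambda\otimes\bar\lambda$ is a multiple of $\lambda$. Therefore
$$\sum_g\nu(g)\|V_1(y_g)\|_2^2\le\|V_1\|_{cb}^2\|U\|_{cb}^2\,\|\lambda(\nu)\|.\tag{8}$$
By approximation in $\ell_1(\Gamma)$, (8) holds for every probability measure $\nu$.

**Conclusion.** Let $\mu$ be a symmetric probability measure on $\Gamma$ with full support. Since $\Gamma$ is non-amenable, $\|\lambda(\mu)\|<1$ by Kesten's theorem. Let $m$ be a cluster point of the averages $\frac1l\sum_{j=1}^l\mu^{*j}$. By (8), $m_g\|V_1(y_g)\|_2^2=0$. Hence
$$m_g\,\tau(V_0(y_g)u_g)=m_g\,\tau(V(y_g)u_g)=1.$$
Proposition 6, applied to $V_0$, gives a nonzero normal \*-homomorphism from $zL(\Gamma)$ into a finite-trace corner of $L(\Lambda)\bar\otimes B(\ell_2)$.

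When both algebras are factors, this proves (2). For (1), Arias's theorem lets us take $\Lambda=F_2$. Since $L(F_2)\subset L$ and $z$ was arbitrary, (F3) and Lemma 3 give $L(\Gamma)\hookrightarrow L\hookrightarrow L(F_n)$. ∎

## 7. Maps that need not be normal

**Proof of Theorem D.** Let $\rho$ be the right regular representation of $\Gamma$. For $T\in\rho(H)'$, the operator $\rho(g)T\rho(g)^*$ depends only on $gH$. Averaging it against an invariant mean on $\Gamma/H$ gives a unital completely positive projection of $\rho(H)'$ onto $\rho(\Gamma)'=L(\Gamma)$. Since $\rho(H)'\cong L(H)\bar\otimes B(\ell_2(\Gamma/H))$, we get
$$L(\Gamma)\prec L(H)\bar\otimes B(\ell_2).$$

For any von Neumann algebra $Q$, we have $Q\bar\otimes B(\ell_2)\prec\prod_kM_k(Q)$. Indeed, send an infinite matrix to its sequence of finite corners, and return by a weak\* limit along a free ultrafilter. Using $L(H)\simeq L$ and (F3), we obtain
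$$L(\Gamma)\prec\prod_kM_k(L(H))\simeq\prod_kM_k(L)\cong\ell_\infty(L)\prec L\simeq L(H)\prec L(\Gamma).$$
Lemma 2 gives $L(\Gamma)\simeq\ell_\infty(L)\simeq L\simeq L(F_2)$.

For the examples, note that finite-index subgroups are co-amenable, and so are normal subgroups with amenable quotient. The fundamental group of a closed hyperbolic surface has a non-abelian free commutator subgroup. The fundamental group of a finite-volume hyperbolic 3-manifold has a finite-index subgroup $\pi_1(\Sigma)\rtimes\mathbb Z$, where $\Sigma$ is a closed or punctured hyperbolic surface [Ag, Wi]. Now apply the first assertion repeatedly. ∎

For Theorem E we use the following facts from [Ki] and [Oz2]. QWEP passes to biduals, to corners and to ranges of conditional expectations. It also passes from a von Neumann algebra $P$ to $P\bar\otimes B(\ell_2)$. A II$_1$ factor with separable predual is QWEP if and only if it is Connes embeddable.

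**Proof of Theorem E.** Let $M$ be the factor. Passing to the bidual, we obtain a normal cb surjection $V:P\to M$ with $P$ a QWEP von Neumann algebra. Let $\varphi$ be as in Lemma 1. Cutting down by its support, we may assume that $\varphi$ is faithful. Let $\Omega$, $\Delta$ and $\sigma_t$ be its GNS vector, modular operator and modular group.

By Lemma 1, the map $y\Omega\mapsto V(y)$ extends to a contraction $V_2$ into $L_2(M)$. Moreover,
$$\|V_2\xi\|\le\|\Delta^{1/2}\xi\|\qquad(\xi\in\operatorname{dom}\Delta^{1/2}),$$
because $\|\Delta^{1/2}y\Omega\|=\|y^*\Omega\|$ and $P\Omega$ is a core for $\Delta^{1/2}$.

Let $E=1_{(0,1]}(\Delta)$. For $x>0$ we have $|x^{it}-1|\le|t|\max(x^{1/2},x^{-1/2})$. Hence
$$\begin{aligned}
\|V(\sigma_t(y)-y)\|_2&\le\|\Delta^{1/2}(\Delta^{it}-1)Ey\Omega\|+\|(\Delta^{it}-1)(1-E)y\Omega\|\\
&\le|t|\,(\|y\Omega\|+\|y^*\Omega\|)\le2|t|\,\|\Omega\|\,\|y\|.
\end{aligned}\tag{9}$$

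Let $N=P\rtimes_\sigma\mathbb R\subset P\bar\otimes B(L_2(\mathbb R))$, with canonical embedding $\iota:P\to N$. The algebra $N$ is semifinite, and it is the fixed-point algebra of an action of $\mathbb R$ on $P\bar\otimes B(L_2(\mathbb R))$ [Ta, Chs. X and XII]. Averaging over $\mathbb R$ gives a conditional expectation onto $N$, so $N$ is QWEP.

Slicing by the unit vector $\varepsilon^{-1/2}1_{[0,\varepsilon]}$ gives a normal unital completely positive map $\Psi:N\to P$ with
$$\Psi(\iota(y))=\frac1\varepsilon\int_0^\varepsilon\sigma_{-t}(y)\,dt.$$
Choose $G$, $m$ and a bounded family $(y_g)$ in $P$ with $V(y_g)=g^*$, as in the proof of Theorem B. By (9), for small $\varepsilon$,
$$\sup_g\|V\Psi(\iota(y_g))-g^*\|_2\le\tfrac12.$$
So (5) holds for the map $V\Psi$ and the family $(\iota(y_g))$.

By Proposition 6, the factor $M$ embeds unitally in a finite-trace corner of $N\bar\otimes B(\ell_2)$. That corner is QWEP and has a conditional expectation onto $M$. Hence $M$ is QWEP. ∎
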